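\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\defeq}{\vcentcolon=}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Kloosterman sums over primes and products of two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that for almost all $a\le x^{\eps}$ the normalized Kloosterman sums $S(a,1;c)/\sqrt c$ have mean value zero over the products of two primes $c\le x$, and are orthogonal to the M\"obius function. Over prime moduli we obtain mean value zero for almost all $a\le x^{1/3+\eps}$. The main tool is a trace inequality for graphs with labelled edges.
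\end{abstract}
\maketitle

\section{Introduction}
For integers $m$, $n$ and $c\ge1$, the Kloosterman sum is
\[
S(m,n;c)\defeq\sum_{\substack{d\bmod c\\(d,c)=1}}e\Big(\frac{md+n\bar d}{c}\Big),
\]
where $e(t)\defeq e^{2\pi it}$ and $d\bar d\equiv1\pmod c$. These sums are real and take both signs. For example, $S(1,1;3)=-1$ and $S(1,1;5)=(3-\sqrt5)/2$. Define
\[
\Kl(a;c)\defeq c^{-\frac12}S(a,1;c).
\]

Linnik and Selberg conjectured that there is a great deal of cancellation when Kloosterman sums are added over the modulus $c$. Kuznetsov \cite{Ku} obtained a power saving, and Goldfeld and Sarnak \cite{GS} treated general multiplier systems. Gonz\'alez \cite{Go} made their bound explicit for the eta multiplier and used it to estimate the smallest parts function. Much less is known when the number of prime factors of $c$ is prescribed. Let $\cP_j(x)$ be the set of squarefree $c\le x$ with exactly $j$ prime factors, so that
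\[
\#\cP_j(x)\sim\frac{x(\log\log x)^{j-1}}{(j-1)!\,\log x}.
\]
For $a\ge1$ one expects that
\begin{equation}\label{eq:conj}
\sum_{c\in\cP_j(x)}\Kl(a;c)=o\big(\#\cP_j(x)\big).
\end{equation}
When $j=1$ this is the first moment in Katz's horizontal Sato--Tate conjecture \cite{Ka}; for general $j$ see \cite[Conj.~12.12]{FKMS}. Duke, Friedlander and Iwaniec \cite{DFI} solved the corresponding problem for Sali\'e sums to prime moduli. As far as we know, \eqref{eq:conj} is open for every $a$ and $j$. The closest result is the following theorem of Drappeau and Maynard, which is nontrivial only in the presence of exceptional characters.

\begin{theorem}[\cite{DM}, Thm.~1.1]
For each $\eps>0$ there are $A,B>0$ such that, if $\chi$ is a primitive real character modulo $D\ge3$ and $x\ge D^A$, then
\[
\Big|\sum_{p<x}\Kl(1;p)\Big|\le\pi(x)\big(\eps+BL(1,\chi)\log x\big).
\]
\end{theorem}

They prove a similar result for products of two primes. Our results need no hypothesis on $L$-functions, but they allow a small set of exceptional $a$. We say that a statement holds for \emph{almost all} $a\le x^\alpha$ if it fails for $o(x^\alpha)$ positive integers $a\le x^\alpha$ as $x\to\infty$. The large sieve gives \eqref{eq:conj} for almost all $a\le x^\alpha$ when $\alpha>1$ (see Shparlinski \cite{Sh} for the Sato--Tate law on average over both arguments). We know of no such result with $\alpha<1$. For $j\ge2$ we show that $\alpha$ may be arbitrarily small.

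\begin{theorem}\label{thm:almostprimes}
Fix $0<\alpha\le1/2$ and $j\ge2$. Then for almost all $a\le x^\alpha$ we have
\[
\sum_{c\in\cP_j(x)}\Kl(a;c)\ll\frac{x(\log\log\log x)^{j-1}}{\log x}.
\]
In particular, \eqref{eq:conj} holds for almost all $a\le x^\alpha$.
\end{theorem}

For prime moduli we need a longer range of $a$, and in this range the saving is larger.

\begin{theorem}\label{thm:primes}
Fix $1/3<\alpha\le1/2$ and $B>0$. Then for almost all $a\le x^\alpha$ we have
\[
\sum_{p\le x}\Kl(a;p)\ll\frac{x}{(\log x)^B}.
\]
The same is true of the sum over $\cP_j(x)$ for each fixed $j$.
\end{theorem}

El Abdalaoui, Shparlinski and Steiner \cite{ESS} conjectured that $\Kl(a;c)$ is orthogonal to $\mu(c)$, relative to the sum of the absolute values. We prove this for almost all $a$ in the same short range as in Theorem~\ref{thm:almostprimes}.

\begin{theorem}\label{thm:mobius}
Fix $0<\alpha\le1/2$. Then for almost all $a\le x^\alpha$ we have
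\[
\sum_{c\le x}\mu(c)\Kl(a;c)\ll\frac{x(\log\log x)^4}{\log x}=o\Big(\sum_{c\le x}|\Kl(a;c)|\Big).
\]
\end{theorem}

Fouvry and Michel \cite{FM2} proved that $\Kl(1;c)$ changes sign infinitely often on squarefree moduli with at most $23$ prime factors. After many improvements, this number has recently been lowered to three \cite{HLZ,LZ}. Drappeau and Maynard \cite{DM} reach two if exceptional characters exist. For almost all $a$ we reach two unconditionally.

\begin{corollary}\label{cor:signs}
Suppose that $j=2$ and $1/3<\alpha\le1/2$, or that $j\ge3$ and $0<\alpha\le1/2$. Then for almost all $a\le x^\alpha$, the sum $\Kl(a;c)$ takes each sign for $\gg x(\log\log x)^{j-2}/\log x$ moduli $c\in\cP_j(x)$.
\end{corollary}

None of these results applies to a prescribed value of $a$. They all come from the following estimate, in which $\Omega$ counts prime factors with multiplicity. An integer is \emph{$z$-smooth} if it has no prime factor larger than $z$, and $c_z$ denotes the largest $z$-smooth divisor of $c$.

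\begin{theorem}\label{thm:main}
Fix positive numbers $\alpha,\beta,\sigma,\eta$ with
\begin{equation}\label{eq:params}
\alpha\le\tfrac12,\qquad\beta\le\sigma,\qquad1-\alpha<2\sigma<1-\beta,\qquad2\eta<\alpha-\beta.
\end{equation}
Let $z=x^\sigma$ and $2\le y\le x^\beta$. Let $\mathcal A$ be the set of $a\le x^\alpha$ which have a divisor in $[x^\eta,x^{(\alpha-\beta)/2}]$. Let $f(c)=F(c_z,\Omega(c/c_z))$, where $F$ is any function with $|F|\le1$. Suppose that either
\begin{enumerate}
\item[(i)] $F(s,l)=0$ unless $s$ has a prime factor in $(y,x^\beta]$, or
\item[(ii)] $\beta=\sigma$ and $\log y\le\frac12\sqrt{\log x}$.
\end{enumerate}
Then
\[
\sum_{a\in\mathcal A}\Big|\sum_{c\le x}f(c)\Kl(a;c)\Big|\ll x^{1+\alpha}y^{-\delta}(\log x)^C,
\]
where $\delta>0$, $C$ and the implied constant depend only on $\alpha,\beta,\sigma,\eta$.
\end{theorem}

The proof has two parts. Fouvry and Michel \cite{FM2} showed that Kloosterman sums have level of distribution $x^{1/2}$, up to logarithms. With the average over $a$, the estimates of Deshouillers and Iwaniec \cite{DI} raise this level to $x^{(1+\alpha)/2-\eps}$. Information of this kind cannot detect the parity of the number of prime factors. The new ingredient is a bound, with arbitrary coefficients, for moduli $rk$ in which $r$ is a small prime and no prime power dividing $k$ exceeds $\sqrt k$. The prime factors of $k$ may be far larger than $a$, so we treat the Kloosterman sums to these moduli as unknown bounded functions. There are few of these functions compared with the number of terms, and they can be eliminated along the closed walks of a graph. What is left is a product of Kloosterman sums modulo $r$, and such products are known to oscillate.

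The elimination adapts ideas from the refutation of systems of parity constraints. The Cauchy--Schwarz step for constraints in three variables appears in \cite{CGL}. The trace method for arbitrary hypergraphs, and its normalization by degrees, come from \cite{GKM,HKM}; see \cite{GLY} for pseudorandom signs. Walks with repeated labels are counted in a similar way in work on rainbow cycles \cite{Ja}. We add a tensor power, which compensates for the very small saving available modulo $r$.

Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:graph} we prove the inequality for graphs, and in Section~\ref{sec:smooth} we apply it to Kloosterman sums. Section~\ref{sec:level} contains the level of distribution. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and deduce the other results in Section~\ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $x$ is large and $p$, $r$ denote primes. The letter $\eps$ denotes an arbitrarily small positive number and $C$ a constant; both may change from line to line. Constants may depend on $\eps$ and on the parameters which have been fixed.

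Let $\tau_i$ be the $i$-fold divisor function and $\tau=\tau_2$. For all $a$ and $c$ we have the Weil bound \cite[Cor.~11.12]{IK}
\begin{equation}\label{eq:weil}
|\Kl(a;c)|\le\tau(c).
\end{equation}
For $(c_1,c_2)=1$ the Chinese remainder theorem gives
\begin{equation}\label{eq:mult}
\Kl(a;c_1c_2)=\Kl(a\bar c_2^{\,2};c_1)\Kl(a\bar c_1^{\,2};c_2).
\end{equation}
If $g$ is multiplicative and $0\le g\le\tau^B$, then by \cite[Thm.~III.3.5]{Te}
\begin{equation}\label{eq:mean}
\sum_{n\le x}g(n)\ll_B\frac{x}{\log x}\exp\Big(\sum_{p\le x}\frac{g(p)}p\Big).
\end{equation}
In particular $\sum_{n\le x}\tau(n)^B\ll x(\log x)^C$. For $2\le y\le x$ we have \cite[Thm.~III.5.1]{Te}
\begin{equation}\label{eq:smoothcount}
\#\{n\le x:\ n\text{ is $y$-smooth}\}\ll x\exp\Big(-\frac{\log x}{2\log y}\Big).
\end{equation}

We use two results of Fouvry, Kowalski and Michel, which rest on the work of Deligne and Katz. The first is a special case of \cite[Cor.~1.6]{FKM2}.

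\begin{lemma}\label{lem:products}
Let $b_1,\dots,b_s\in\mathbb F_p^\times$, with $b_i\ne b_1$ for $i>1$. Then
\[
\sum_{n\bmod p}\ \prod_{i=1}^s\Kl(b_in;p)\ll_s p^{\frac12}.
\]
\end{lemma}

The second is \cite[Thm.~1.5]{FKM1} for the symmetric powers of the Kloosterman sheaf. It is needed only for the lower bound in Lemma~\ref{lem:lower}. Define the polynomial $U_i$ by $U_i(2\cos\theta)=\sin((i+1)\theta)/\sin\theta$.

\begin{lemma}\label{lem:vertical}
For $i\ge1$, $p\nmid b$ and $P\ge2$ we have
\[
\sum_{\substack{r\le P\\ r\ne p}}U_i\big(\Kl(b\bar r^{\,2};p)\big)\ll_i P(1+p/P)^{\frac1{12}}p^{-\frac1{50}}.
\]
\end{lemma}

Finally we recall the spectral theory of $\Gamma_0(q)$ from \cite{DI}. We write $\int_{(q)}d\varpi$ for the sum over orthonormal bases of holomorphic and Maass cusp forms, together with the integral over Eisenstein series. Each $\varpi$ has normalized Fourier coefficients $\nu_\varpi(n)$ at $\infty$ and a spectral parameter $t_\varpi$ (the weight, for holomorphic forms). This parameter is real except for the \emph{exceptional} Maass forms, for which $t_\varpi=i\theta_\varpi$ with $0<\theta_\varpi\le1/4$. For smooth $\Phi$ of compact support in $(0,\infty)$, Kuznetsov's formula \cite[Thm.~1]{DI} reads
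\begin{equation}\label{eq:kuz}
\sum_{c\equiv0\bmod q}\frac{S(a,1;c)}c\,\Phi\Big(\frac{4\pi\sqrt a}c\Big)=\int_{(q)}\widetilde\Phi(\varpi)\,\nu_\varpi(a)\overline{\nu_\varpi(1)}\,d\varpi,
\end{equation}
where $\widetilde\Phi$ is a Bessel transform of $\Phi$. Suppose that $Z\le1$, that $\Phi$ is supported in $[Z,50Z]$, and that $\Phi^{(i)}\ll Z^{-i}$ for $0\le i\le2$. Then by \cite[Lemma~7.1]{DI}
\begin{equation}\label{eq:bessel}
\widetilde\Phi(\varpi)\ll(1+|\log Z|)\times
\begin{cases}
Z^{-2\theta_\varpi}&\text{if $\varpi$ is exceptional,}\\
(1+|t_\varpi|)^{-\frac52}&\text{otherwise.}
\end{cases}
\end{equation}
Let $A\ge1/2$, let $T,Q,X\ge1$, and let $\gamma_a$ be independent of $q$ with $|\gamma_a|\le1$. Then \cite[Thms.~2 and 6]{DI} give
\begin{align}
\int_{(q),\ |t_\varpi|\le T}\Big|\sum_{A<a\le2A}\gamma_a\nu_\varpi(a)\Big|^2d\varpi&\ll\Big(T^2+\frac{A^{1+\eps}}q\Big)A,\label{eq:sieve}\\
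\sum_{q\le Q}\ \sum_{\substack{\varpi\text{ exceptional}\\ \text{for }\Gamma_0(q)}}X^{4\theta_\varpi}\Big|\sum_{A<a\le2A}\gamma_a\nu_\varpi(a)\Big|^2&\ll(QA)^\eps(Q+AX)A.\label{eq:excsieve}
\end{align}

\section{Bounds for labelled graphs}\label{sec:graph}
In this section $G$ is a finite bipartite graph with at most $V$ vertices, in which multiple edges are allowed. Each edge carries two distinct \emph{labels}, and at any vertex a given label lies on at most $\Delta$ edges. Let $\cH$ be a finite set and let $\E$ denote the average over $\cH$. Each vertex $v$ and each edge $e$ is assigned a function
\[
\varphi_v:\cH\to[-1,1],\qquad t_e:\cH\to[-1,1].
\]
The next proposition says that if the $t_e$ are sufficiently independent, then few of them can correlate with the product of the functions at their endpoints. Nothing further is assumed about the $\varphi_v$.

\begin{proposition}\label{prop:graph}
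Let $\ell\ge1$ be an integer and let $0<\rho<1$. Suppose that
\begin{equation}\label{eq:indep}
|\E(t_{e_1}\cdots t_{e_{2\ell}})|\le\rho^{4\ell}
\end{equation}
whenever some label lies on $e_i$ for exactly one index $i$. Then the number of edges $e=uv$ with $|\E(\varphi_u\varphi_vt_e)|\ge\rho$ is at most
\[
16\,\ell\,\Delta\,\rho^{-4}\,V(2V)^{\frac2\ell}.
\]
\end{proposition}

\begin{proof}
Suppose that there are $dV>0$ such edges, and delete all the others. Then repeatedly delete a vertex of degree less than $d$, as long as there is one. This removes fewer than $dV$ edges. We are left with a graph with $E>0$ edges in which each vertex $v$ has degree $d_v\ge d$, and we work in this graph.

Let $J$ be the least positive even integer with $\rho^{2\ell J}\le1/(2V)$. Then
\begin{equation}\label{eq:J}
\frac{\rho^{4\ell}}{2V}<\rho^{2\ell J}\le\frac1{2V}.
\end{equation}
For $\mathbf h=(h_1,\dots,h_J)\in\cH^J$ define a real symmetric matrix $W$ and a vector $\psi$ by
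\[
W_{uv}\defeq\frac1{\sqrt{d_ud_v}}\sum_{e=uv}\ \prod_{i=1}^Jt_e(h_i),\qquad
\psi_v\defeq\sqrt{\frac{d_v}{2E}}\ \prod_{i=1}^J\varphi_v(h_i).
\]
We have $\|\psi\|\le1$. Since $J$ is even, averaging over $\mathbf h$ gives
\[
\E_{\mathbf h}\langle W\psi,\psi\rangle=\frac1E\sum_{e=uv}\big(\E(\varphi_u\varphi_vt_e)\big)^J\ge\rho^J.
\]
Now $\tr W^{2\ell}\ge\langle W\psi,\psi\rangle^{2\ell}$, so Jensen's inequality gives
\begin{equation}\label{eq:trace}
\rho^{2\ell J}\le\E_{\mathbf h}\tr W^{2\ell}=\sum\frac{\big(\E(t_{e_1}\cdots t_{e_{2\ell}})\big)^J}{d_{v_0}\cdots d_{v_{2\ell-1}}}.
\end{equation}
The sum is over walks $v_0,e_1,v_1,\dots,e_{2\ell},v_{2\ell}$ with $v_{2\ell}=v_0$. The summand is nonnegative, so we may drop the last condition. For fixed $v_0$, the weight $(d_{v_0}\cdots d_{v_{2\ell-1}})^{-1}$ is then the law of the simple random walk started at $v_0$.

Call a walk \emph{degenerate} if no label occurs on it exactly once. Call the $i$th step \emph{old} if $e_i$ shares a label with one of $e_1,\dots,e_{i-1}$. A degenerate walk has at most $2\ell$ distinct labels, and a step which is not old introduces two new labels. So a degenerate walk has at least $\ell$ old steps. Given the earlier steps, a step is old with probability at most $4\ell\Delta/d$. Hence a walk is degenerate with probability at most
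\[
\binom{2\ell}{\ell}\Big(\frac{4\ell\Delta}d\Big)^\ell\le\Big(\frac{16\ell\Delta}d\Big)^\ell.
\]
We apply \eqref{eq:indep} to the other walks in \eqref{eq:trace} and obtain
\[
\rho^{2\ell J}\le V\rho^{4\ell J}+V\Big(\frac{16\ell\Delta}d\Big)^\ell.
\]
By \eqref{eq:J} the first term on the right is at most half of the left side. Using \eqref{eq:J} again, we find that $(16\ell\Delta/d)^\ell\ge\rho^{4\ell}(2V)^{-2}$. This is the required bound for $d$.
\end{proof}

\section{Bounds for moduli without a dominant prime factor}\label{sec:smooth}
Say that $k$ is \emph{balanced} if every prime power dividing $k$ is at most $\sqrt k$.

\begin{lemma}\label{lem:split}
A balanced $k$ can be written as $k_1k_2k_3$ with the $k_i$ pairwise coprime and
\[
k_1\le k_2k_3,\qquad k_2\le k_1k_3,\qquad k_3\le\min(k_1,k_2).
\]
\end{lemma}
\begin{proof}
Start with the factorization of $k$ into powers of distinct primes, inserting factors $1$ if there are fewer than three. While there are at least four factors, replace the two smallest by their product, which is at most $\sqrt k$. We end with three coprime factors, each at most $\sqrt k$. Let $k_3$ be the smallest.
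\end{proof}

\begin{proposition}\label{prop:smooth}
Fix $0<\eta\le1/2$ and $B\ge0$. There are $\delta>0$ and $C$ with the following property. Let $M,X\in[x^\eta,x]$, let $2\le R\le x$, and let $N\ge Rx^\eta$. Suppose that $|w(r,k)|\le\tau(k)^B$, and that $w(r,k)=0$ unless $k$ is balanced and $r\nmid k$. Then
\[
\sum_{m\le M}\ \sum_{n\le N}\ \sum_{R<r\le2R}\Big|\sum_{k\le X}w(r,k)\Kl(mn;rk)\Big|\ll MNXR^{1-\delta}(\log x)^C.
\]
\end{proposition}

\begin{proof}
We may assume that $w$ is real. We may also assume that $R\ge(\log x)^4$, since otherwise \eqref{eq:weil} suffices. There are $O(M^{3/4}X)$ pairs $m,k$ with $(m,k)>M^{1/4}$, and by \eqref{eq:weil} we may discard them.

Fix one factorization as in Lemma~\ref{lem:split} for each balanced $k$. At the cost of a factor $O((\log x)^3)$ we restrict to $K_i\le k_i<2K_i$ for $i=1,2,3$, where the $K_i\ge1$ are powers of $2$. With $K\defeq K_1K_2K_3$, we may assume that $K\le X$ and $K_3\le\min(K_1,K_2)$. Let $\mathcal K_m$ be the set of those $k$ which remain for a given $m$.

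Let $\cH$ be the set of pairs $(r,n)$ with $R<r\le2R$ and $n\le N$. For $k\in\mathcal K_m$, and for a residue class $b$ modulo $q$, define functions on $\cH$ by
\[
t_{m,k}(r,n)\defeq\frac{w(r,k)}{2\tau(k)^B}\Kl(mn\bar k^2;r),\qquad
\varphi_{q,b}(r,n)\defeq\frac{\Kl(bn\bar r^{\,2};q)}{\tau(q)}.
\]
These are taken to be $0$ when $r\mid k$ and when $r\mid q$, respectively. They have values in $[-1,1]$. Put $b_i\defeq m\,\overline{(k/k_i)}^{\,2}\bmod k_i$. Then \eqref{eq:mult} gives
\[
w(r,k)\Kl(mn;rk)=2\tau(k)^{B+1}\big(t_{m,k}\,\varphi_{k_1,b_1}\varphi_{k_2,b_2}\varphi_{k_3,b_3}\big)(r,n).
\]
Since $\#\cH\ll RN$, it is enough to show that
\begin{equation}\label{eq:goal}
\Sigma\defeq\E\sum_{m\le M}\Big|\sum_{k\in\mathcal K_m}\tau(k)^{B+1}t_{m,k}\,\varphi_{k_1,b_1}\varphi_{k_2,b_2}\varphi_{k_3,b_3}\Big|\ll MXR^{-\delta}(\log x)^C.
\end{equation}

The function $\varphi_{k_3,b_3}$ depends only on $m$, on $k_3$, and on $k_1k_2\bmod k_3$. We sort the terms according to these $O(MK_3^2)$ data and apply the Cauchy--Schwarz inequality. This gives
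\begin{equation}\label{eq:cauchy}
\Sigma^2\ll MK_3^2\sum_{(m,k,k')}\big(\tau(k)\tau(k')\big)^{B+1}
\Big|\E\big(t_{m,k}t_{m,k'}\cdot\varphi_{k_1,b_1}\varphi_{k_2',b_2'}\cdot\varphi_{k_1',b_1'}\varphi_{k_2,b_2}\big)\Big|,
\end{equation}
where $m\le M$, where $k,k'\in\mathcal K_m$, where $k_i'$ and $b_i'$ are the quantities attached to $m$ and $k'$, and where
\begin{equation}\label{eq:cong}
k_3=k_3',\qquad k_1k_2\equiv k_1'k_2'\pmod{k_3}.
\end{equation}
The terms with $k=k'$ contribute $O(MK(\log x)^C)$ to the sum in \eqref{eq:cauchy}. Each $k$ satisfies \eqref{eq:cong} with $O(K_1K_2/K_3)$ values of $k'$, so by the inequality $2st\le s^2+t^2$ we have
\begin{equation}\label{eq:total}
\sum_{(m,k,k')}\big(\tau(k)\tau(k')\big)^{B+1}\ll M(K_1K_2)^2(\log x)^C.
\end{equation}

We now form a bipartite graph whose edges are the triples $e=(m,k,k')$ in \eqref{eq:cauchy} with $k\ne k'$. The edge $e$ joins the left vertex $u$ and the right vertex $v$ given by
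\[
u=(k_1,b_1,k_2',b_2'),\qquad v=(k_1',b_1',k_2,b_2).
\]
There are $V\ll(K_1K_2)^2$ vertices. We put
\[
\varphi_u\defeq\varphi_{k_1,b_1}\varphi_{k_2',b_2'},\qquad\varphi_v\defeq\varphi_{k_1',b_1'}\varphi_{k_2,b_2},\qquad t_e\defeq t_{m,k}t_{m,k'}.
\]
The labels of $e$ are the two distinct rational numbers $m/k^2$ and $m/k'^2$.

To bound $\Delta$, fix a left vertex $u$ and a rational number $\xi$, and consider the edges at $u$ with $m/k^2=\xi$. The squarefree part of $m$ is determined by $\xi$, so there are at most $M^{1/2}$ choices for $m$. Each determines $k$, and hence $k_3$. Since $u$ records $k_2'$, it remains to count the possible $k_1'$. Its class modulo $k_3$ is fixed by \eqref{eq:cong}. Modulo $k_2'$ it is a unit satisfying $m\,\overline{(k_1'k_3)}^{\,2}\equiv b_2'$. The quotient of two such units is a square root of $1$ modulo $k_2'/(m,k_2')$, so there are at most $2\tau(k_2')(m,k_2')\ll M^{1/4}x^\eps$ of them. Finally, $k_1'\le k_2'k_3$, so $k_1'$ is determined by its class modulo $k_2'k_3$. The edges at $u$ with $m/k'^2=\xi$ are counted in the same way, by determining $k_2$ modulo $k_1k_3$. Interchanging $k$ and $k'$ handles the right vertices. Therefore
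\begin{equation}\label{eq:Delta}
\Delta\ll M^{\frac34}x^\eps.
\end{equation}

Next we verify \eqref{eq:indep} with
\[
\ell\defeq\lceil50/\eta\rceil,\qquad\rho\defeq R^{-\frac{\eta}{8\ell}}.
\]
The product in \eqref{eq:indep} has the form $\prod_{i=1}^{4\ell}t_{m_i,l_i}$ with $m_i,l_i\le x$, and after reordering we have $m_i/l_i^2\ne m_1/l_1^2$ for $i>1$. The integer
\[
D\defeq\prod_im_il_i\cdot\prod_{i>1}(m_1l_i^2-m_il_1^2)
\]
is nonzero and has $O(\log x)$ prime factors. So the proportion of primes $r\in(R,2R]$ which divide $D$ is $O((\log x)^2/R)=O(R^{-1/2})$. For any other $r$, the product equals $\prod_i\Kl(m_i\bar l_i^{\,2}n;r)$ times a number in $[-1,1]$ which is independent of $n$. We split the range of $n$ into complete periods and use Lemma~\ref{lem:products}; the sum over $n\le N$ is $O(Nr^{-1/2}+r)$. Thus the left side of \eqref{eq:indep} is $O(R^{-1/2}+R/N)=O(R^{-\eta})$. For large $x$ this is at most $R^{-\eta/2}=\rho^{4\ell}$.

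We have $\rho^{-4}\le x^{1/\ell}$, $V\ll x^2$ and $x^{5/\ell}\le M^{1/10}$. By Proposition~\ref{prop:graph} and \eqref{eq:Delta}, the number of edges with $|\E(\varphi_u\varphi_vt_e)|\ge\rho$ is therefore
\[
\ll M^{\frac34+\frac1{10}}(K_1K_2)^2x^\eps.
\]
These edges contribute $O(M^{7/8}(K_1K_2)^2)$ to the sum in \eqref{eq:cauchy}. For the other edges we use \eqref{eq:total}. Since $K_3\le K^{1/3}$ and $K\le X$, we obtain
\[
\Sigma^2\ll M^2X^2\big(X^{-\frac13}+M^{-\frac18}+\rho\big)(\log x)^C.
\]
This proves \eqref{eq:goal} with $\delta=\eta/(16\ell)$.
\end{proof}

\section{Bounds for moduli in progressions}\label{sec:level}
The following proposition gives a power saving at every level $Q\le(Ax)^{1/2}x^{-\eps}$, provided that $A\ge x^\eps$. Its proof is a standard use of the estimates in \cite{DI}.

\begin{proposition}\label{prop:level}
Let $1\le A\le x^{1/2}$ and $1\le Q\le x$, and let $|\gamma_a|\le1$. Then
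\[
\sum_{q\le Q}\max_{t\le x}\Big|\sum_{a\le A}\gamma_a\sum_{\substack{c\le t\\ q\mid c}}\Kl(a;c)\Big|\ll Ax^{1+\eps}\,\Theta^{\frac14},\qquad\text{where }\ \Theta\defeq\frac Q{\sqrt{Ax}}+A^{-\frac14}.
\]
\end{proposition}

\begin{proof}
Put $U\defeq\Theta^{-1/4}$. By \eqref{eq:weil} we may assume that $U\ge2$. The moduli $c\le2\sqrt x$ contribute $O(Ax^{1/2+\eps})$. After dyadic subdivision it therefore suffices to treat the ranges $A_1<a\le2A_1$ and $L_q<c\le2L_q$. Here $1/2\le A_1\le A$, the numbers $L_q\in[\sqrt x,x]$ are arbitrary, and $\gamma_a=0$ for $a>A$.

Choose a smooth function $g$ with values in $[0,1]$ which equals $1$ on $[1,2]$, is supported in $[1-1/U,2+1/U]$, and satisfies $\int|g^{(i)}|\ll U^{i-1}$ for $1\le i\le4$. By \eqref{eq:weil}, replacing the sharp cutoff by $g(c/L_q)$ causes a total error
\begin{equation}\label{eq:smoothing}
\ll Ax^\eps\sum_{q\le Q}\Big(\frac x{qU}+1\Big)\ll Ax^{1+\eps}\Theta^{\frac14}.
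\end{equation}
By Mellin inversion, $v^{1/2}g(v)=\int_{\mathbb R}G(s)v^{-is}\,ds$ with $G(s)\ll U^3(1+|s|)^{-4}$. Fix a smooth function $\psi$ which is supported in $[1,50]$ and equals $1$ on $[4,36]$. Put
\[
Z_q\defeq\sqrt{A_1}/L_q,\qquad\Phi_{q,s}(u)\defeq\psi(u/Z_q)(u/Z_q)^{is}.
\]
For $A_1<a\le2A_1$ and all $c$ we then have
\begin{equation}\label{eq:separate}
\Kl(a;c)\,g\Big(\frac c{L_q}\Big)=L_q^{\frac12}\int_{\mathbb R}G(s)\Big(4\pi\sqrt{\frac a{A_1}}\Big)^{-is}\,\frac{S(a,1;c)}c\,\Phi_{q,s}\Big(\frac{4\pi\sqrt a}c\Big)\,ds.
\end{equation}

Fix $s$ and absorb the factor $(4\pi\sqrt{a/A_1})^{-is}$ into $\gamma_a$, which remains independent of $q$. Write $\Gamma(\varpi)\defeq\sum_{A_1<a\le2A_1}\gamma_a\nu_\varpi(a)$. The bound \eqref{eq:bessel} applies to $\Phi=(1+|s|)^{-2}\Phi_{q,s}$, and by \eqref{eq:kuz} we must estimate
\begin{equation}\label{eq:spectral}
\sum_{q\le Q}\int_{(q)}\big|\widetilde\Phi(\varpi)\,\Gamma(\varpi)\,\nu_\varpi(1)\big|\,d\varpi.
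\end{equation}
For the non-exceptional spectrum we split $|t_\varpi|$ dyadically and use the Cauchy--Schwarz inequality and \eqref{eq:sieve}. Its contribution is
\[
\ll x^\eps\sum_{q\le Q}A^{\frac12}(1+A/q)^{\frac12}\ll x^\eps A^{\frac12}(Q+A).
\]
For the exceptional spectrum put $X_1\defeq x^{1/2}A_1^{1/4}$ and $X_2\defeq x^{1/2}A_1^{-3/4}$. Both are at least $1$, and we have $Z_q^{-1}\le X_1X_2$ and $A_1X_2=X_1$. By \eqref{eq:excsieve} the contribution is
\[
\ll x^\eps\Big(\sum_{q\le Q}\sum_\varpi X_1^{4\theta_\varpi}|\nu_\varpi(1)|^2\Big)^{\frac12}\Big(\sum_{q\le Q}\sum_\varpi X_2^{4\theta_\varpi}|\Gamma(\varpi)|^2\Big)^{\frac12}\ll x^\eps A^{\frac12}\big(Q+x^{\frac12}A^{\frac14}\big).
\]
Since $A\le x^{1/2}$, it follows that \eqref{eq:spectral} is $O(Ax^{1/2+\eps}\Theta)$. We also have $L_q\le x$ and $\int|G(s)|(1+|s|)^2ds\ll U^3$. So by \eqref{eq:separate} the smoothed sums contribute
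\[
\ll Ax^{1+\eps}U^3\Theta=Ax^{1+\eps}\Theta^{\frac14}.
\]
Together with \eqref{eq:smoothing} this completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Put $A\defeq x^\alpha$. Since $y\le x$, an error which saves a fixed power of $x$ over $Ax$ is acceptable. We first decompose $f$ in the manner of Linnik's identity.

By \eqref{eq:params} we have $\sigma>1/4$, so $\Omega(c/c_z)\le3$ for $c\le x$. The matrix $(i^l)$ with $1\le i\le4$ and $0\le l\le3$ is invertible. Hence there are functions $g_i\ll1$, supported on $z$-smooth integers, such that
\[
F(s,l)=\sum_{i=1}^4g_i(s)\,i^l\qquad(s\text{ $z$-smooth},\ 0\le l\le3).
\]
In case (i), $g_i(s)=0$ unless $s$ has a prime factor in $(y,x^\beta]$. If $t$ is squarefree then $i^{\Omega(t)}=\tau_i(t)$, and $c/c_z$ fails to be squarefree for only $O(x/z)$ integers $c\le x$. By \eqref{eq:weil} we may therefore replace $f$ by one of the four functions
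\[
f_i(c)\defeq g_i(c_z)\,\tau_i(c/c_z).
\]

Let $\mu_z$ be the restriction of $\mu$ to the $z$-smooth integers, and let $\lambda$ be the Dirichlet convolution of $g_i$ with $i$ copies of $\mu_z$. Comparing Dirichlet series, we find that
\[
f_i(c)=\sum_{c=dn_1\cdots n_i}\lambda(d).
\]
Let $w(c)$ be the contribution of the terms in which $n_1,\dots,n_i\le z$. In each of the other terms, let $n$ be the first of $n_1,\dots,n_i$ which exceeds $z$, and put $q=c/n$. This gives
\begin{equation}\label{eq:decomp}
f_i(c)=\sum_{\substack{c=qn\\ n>z}}\lambda'(q)+w(c),\qquad\lambda'(q)\ll\tau(q)^8,\quad w(c)\ll\tau(c)^8.
\end{equation}
The function $w$ is supported on $z$-smooth integers.

For suitable $\gamma_a$ with $|\gamma_a|\le1$, the first term of \eqref{eq:decomp} contributes
\[
\sum_{q\le x/z}\lambda'(q)\sum_{a\le A}\gamma_a\sum_{\substack{qz<c\le x\\ q\mid c}}\Kl(a;c).
\]
We apply Proposition~\ref{prop:level} with $Q=x/z$. Then $\Theta=x^{(1-\alpha)/2-\sigma}+x^{-\alpha/4}$, and both exponents are negative by \eqref{eq:params}. So this contribution is acceptable.

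It remains to treat $w$. In case (i), every $c$ in its support has a prime factor in $(y,x^\beta]$. In case (ii) this is true unless $c$ is $y$-smooth. By \eqref{eq:weil}, \eqref{eq:smoothcount} and the Cauchy--Schwarz inequality, the $y$-smooth $c$ then contribute
\[
\ll Ax(\log x)^C\exp\Big(-\frac{\log x}{4\log y}\Big)\le Axy^{-1}(\log x)^C.
\]
For each of the other $c$, choose a prime factor $r=r(c)\in(y,x^\beta]$ and write $c=rk$. Using \eqref{eq:weil} we discard three further sets of moduli:
\begin{enumerate}
\item[(a)] those with $r\mid k$, which contribute $O(Axy^{-1}(\log x)^C)$;
\item[(b)] those with $c\le x^{2\sigma+\beta}$, which contribute $O(Ax^{2\sigma+\beta+\eps})$;
\item[(c)] those divisible by some $p^e>z$ with $e\ge2$, which contribute $O(Ax^{1+\eps}z^{-1/2})$.
\end{enumerate}
All three are acceptable, since $2\sigma+\beta<1$. For the remaining $c$ we have $k>z^2$, and every prime power dividing $k$ is at most $z$. So $k$ is balanced and coprime to $r$. Define $w(r,k)\defeq w(c)$ for the pairs $(r,k)$ which arise in this way, and $w(r,k)\defeq0$ otherwise.

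Each $a\in\mathcal A$ can be written as $mn$ with $x^\eta\le m\le x^{(\alpha-\beta)/2}$. We split $m$ and $r$ into $O((\log x)^2)$ ranges $M/2<m\le M$ and $R<r\le2R$, with
\[
x^\eta\le M\le2x^{\frac{\alpha-\beta}2},\qquad y\le R\le x^\beta.
\]
In such a range we have $k\le X\defeq x/R$ and $n\le N\defeq2A/M$. Note that $X\ge x^{1/2}$ and $N\ge x^{(\alpha+\beta)/2}\ge Rx^\eta$. By Proposition~\ref{prop:smooth} each range contributes
\[
\ll MNXR^{1-\delta}(\log x)^C\ll Axy^{-\delta}(\log x)^C.
\]
This proves the theorem.\hfill$\square$

\section{Proofs of Theorems \ref{thm:almostprimes}, \ref{thm:primes} and \ref{thm:mobius}}\label{sec:final}
In this section $y\defeq\exp((\log\log x)^2)$. We start by removing the set $\mathcal A$ from Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:almostall}
Let $\alpha,\beta,\sigma$ and $f$ be as in Theorem~\ref{thm:main}, and fix $B>0$. Then for almost all $a\le x^\alpha$ we have
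\[
\Big|\sum_{c\le x}\mu^2(c)f(c)\Kl(a;c)\Big|\le\frac x{(\log x)^B}.
\]
\end{lemma}
\begin{proof}
Replacing $\mu^2(c)$ by $\mu^2(c_z)$ changes the sum by $O(x^{1+\eps}/z)$, and $\mu^2(c_z)$ can be absorbed into $F$. Fix a small $\eta>0$. Since $y^\delta$ grows faster than every power of $\log x$, Theorem~\ref{thm:main} shows that the inequality fails for $o(x^\alpha)$ elements of $\mathcal A$. An integer $a\le x^\alpha$ outside $\mathcal A$ has no prime factor in $[x^\eta,x^{(\alpha-\beta)/2}]$. By \eqref{eq:mean} there are $O(\eta x^\alpha)$ such integers for large $x$, with a constant independent of $\eta$. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

We also need a lower bound which is uniform in $a$. The argument is that of \cite{FM1} and \cite{FKM1}, where $a=1$.

\begin{lemma}\label{lem:lower}
Fix $j\ge2$. Uniformly for $1\le a\le x$, we have $|\Kl(a;c)|\ge(2j)^{-j}$ for $\gg x(\log\log x)^{j-2}/\log x$ moduli $c\in\cP_j(x)$.
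\end{lemma}
\begin{proof}
Let $P_1<\dots<P_j$ be powers of $2$ with
\[
e^{\sqrt{\log x}}\le P_i\le x^{\frac1{100j}}\quad(i\le j-2),\qquad x^{0.46}\le P_{j-1}\le x^{0.48},\qquad\frac x2<2^jP_1\cdots P_j\le x.
\]
Then $x^{1/2}<P_j\le x^{0.54}$. Consider the box of moduli $c=p_1\cdots p_j$ with $P_i<p_i\le2P_i$. These boxes are disjoint, and together they contain $\gg x(\log\log x)^{j-2}/\log x$ moduli.

Fix a box and an index $i$, and choose $i'\in\{j-1,j\}$ different from $i$. Then $P_{i'}\ge p_i^{4/5}$. Fix all the primes except $p_{i'}$. We may suppose that $p_i\nmid a$, since this excludes a proportion $o(1)$ of the box. By \eqref{eq:mult}, the factor of $\Kl(a;c)$ to the modulus $p_i$ is $\Kl(b\bar p_{i'}^{\,2};p_i)$ for some $b$ coprime to $p_i$. By Lemma~\ref{lem:vertical} and Weyl's criterion, as $p_{i'}$ varies this factor is asymptotically distributed with density $\frac1{2\pi}\sqrt{4-t^2}\le\frac1\pi$, uniformly in the other variables. So its absolute value is less than $1/(2j)$ on a proportion at most $1/(\pi j)+o(1)$ of the box. Summing over $i$, we see that on at least half of the box all $j$ factors have absolute value at least $1/(2j)$.
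\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:almostprimes}]
Take $\beta=\alpha/4$ and $\sigma=1/2-\alpha/4$. Let $f$ be the indicator function of the integers $c$ which have $\Omega(c)=j$ and a prime factor in $(y,x^\beta]$. This function falls under case (i). By Lemma~\ref{lem:almostall}, the $c\in\cP_j(x)$ with a prime factor in $(y,x^\beta]$ contribute $O(x/\log x)$ for almost all $a\le x^\alpha$.

For the other moduli we use $|\Kl(a;c)|\le2^j$. If $c>\sqrt x$, then $c=dp$ with $p\ge x^{1/(2j)}$. Summing first over $p$, we find that the number of these moduli is
\[
\ll\sqrt x+\frac x{\log x}\Big(\sum_{p\le y}\frac1p+\sum_{x^\beta<p\le x}\frac1p\Big)^{j-1}\ll\frac{x(\log\log\log x)^{j-1}}{\log x}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
Since $\alpha>1/3$, we can choose $\beta=\sigma$ with $(1-\alpha)/2<\sigma<1/3$. Then \eqref{eq:params} holds for small $\eta$, and we are in case (ii). Apply Lemma~\ref{lem:almostall} to the indicator function of $\Omega(c)=j$.
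\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mobius}]
Take $\beta=\alpha/4$ and $\sigma=1/2-\alpha/4$. Let $f(c)=(-1)^{\Omega(c)}$ if $c$ has a prime factor in $(y,x^\beta]$, and let $f(c)=0$ otherwise. By Lemma~\ref{lem:almostall}, the moduli with such a factor contribute $O(x/\log x)$ for almost all $a\le x^\alpha$. By \eqref{eq:weil} and \eqref{eq:mean}, the others contribute
\[
\ll\frac{x(\log y)^2}{\log x}=\frac{x(\log\log x)^4}{\log x}.
\]
The last assertion of the theorem follows from Lemma~\ref{lem:lower} with $j=7$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:signs}]
We combine Lemma~\ref{lem:lower} with Theorem~\ref{thm:primes} if $j=2$, and with Theorem~\ref{thm:almostprimes} if $j\ge3$. For almost all $a\le x^\alpha$ and for either sign we obtain
\[
\sum_{c\in\cP_j(x)}\big(|\Kl(a;c)|\pm\Kl(a;c)\big)\gg\frac{x(\log\log x)^{j-2}}{\log x}.
\]
Each term is at most $2^{j+1}$, and it vanishes unless $\pm\Kl(a;c)>0$.
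\end{proof}

\end{document}
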